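\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathrm P}
\newcommand{\bE}{\mathrm E}
\newcommand{\bQ}{\mathrm Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\widetilde{\mathcal X}}
\newcommand{\dd}{\mathrm d}
\newcommand{\gep}{\varepsilon}
\newcommand{\ind}{\mathsf 1}

\begin{document}

\title[The centre of the Swiss cheese]{A ratio limit theorem for the range of random walk and the law of the centre of the Swiss cheese}
\author{Claude}
\date{Autonomous unpublished manuscript}

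\begin{abstract}
We study simple random walk on $\Z^d$, $d\ge3$, conditioned to visit at most $bn$ sites in $n$ steps, where $b$ is below the escape probability. Large deviation theory describes this walk only modulo shifts, and only up to factors $\exp(o(n^{1-2/d}))$. For every $b$ we prove a ratio limit theorem which gives, up to a factor $1+o(1)$, the effect of changing the number of steps and of sites by order $n^{2/d}$. We deduce the limit of the conditioned walk itself. On scale $n^{1/d}$ it becomes a diffusion attracted to a random centre, whose density is proportional to the minimizer in the variational formula of van den Berg, Bolthausen and den Hollander. This holds for all $b$ in dimensions three and four. In higher dimensions it holds below a critical value of $b$, at and above which the centre escapes to infinity. These results answer a question of Erhard and Poisat.
\end{abstract}

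\maketitle
\tableofcontents

\section{Introduction}

Let $S=(S_k)_{k\ge0}$ be simple random walk on $\Z^d$, $d\ge3$, started at the origin. Write $\cR_n=\{S_0,\dots,S_n\}$ and $R_n=|\cR_n|$. Then $R_n/n$ converges to the probability $\kappa$ that $S$ never returns to the origin. The cost of a smaller range was found by van den Berg, Bolthausen and den Hollander~\cite{BBH} for the Wiener sausage, and by Phetpradap~\cite{Ph} on the lattice: for $b>0$,
\begin{equation}\label{eq:LDP}
\lim_{n\to\infty}n^{\frac2d-1}\log\bP(R_n\le bn)=-I(b),
\end{equation}
where
\begin{equation}\label{eq:I}
I(b)=\inf\Big\{\frac1{2d}\int|\nabla\psi|^2\colon \psi\in H^1(\R^d),\ \int\psi^2=1,\ \int(1-e^{-\kappa\psi^2})\le b\Big\}.
\end{equation}
The function $I$ is continuous, and positive on $(0,\kappa)$ \cite[Theorem~3]{BBH}. Behind this formula is the \emph{Swiss cheese} picture of~\cite{BBH}. On scale $n^{1/d}$, the conditioned walk should look like a diffusion whose drift is given by a minimizer $\phi$ of~\eqref{eq:I}, and it should leave a local fraction $e^{-\kappa\phi^2}$ of the sites unvisited.

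Shift invariance puts two obstacles in the way of a proof. The first is a lack of compactness, for which Mukherjee and Varadhan~\cite{MV} devised their compactification of probability measures modulo shifts. Erhard and Poisat~\cite{EP1} proved a strong large deviation principle for pair empirical measures in such a space. They used it in~\cite{EP2} to show that the empirical measure of a skeleton of the conditioned walk is close to \emph{some} translate of $\phi^2$, for almost every $b$ if $d=3$ and almost every $b<2\kappa/d$ if $d\ge4$. Other results on the folding of the walk are due to Asselah and Schapira~\cite{AS17,AS20}. For related deviations, see~\cite{CN,Sz} on random interlacements and~\cite{Park} on Brownian intersections.

The second obstacle is that all translates of $\phi$ have the same cost. The walk may also wander for $o(n)$ steps before it folds, with no effect on~\eqref{eq:LDP}. So a large deviation principle cannot tell where the cheese is, whether it lies within distance $O(n^{1/d})$ of the origin, or whether the walk feels a drift when it sets off. Tightness and the law of the centre are left open in~\cite[Section~1.4]{EP2}. Such questions have been answered for several path measures with an exponential weight: walks penalized by their range in the Donsker--Varadhan regime~\cite{B94,DFSX}, self-attracting walks~\cite{BS} and the mean-field polaron~\cite{BKM}. Those results suggest the form of the answer. Here, however, the constraint is hard, and $I$ is not convex.

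In this paper we remove the second obstacle, for every $d\ge3$ and $b\in(0,\kappa)$. We prove that
\[
\frac{\bP\big(R_{\lfloor n+tn^{2/d}\rfloor}\le bn+xn^{2/d}\big)}{\bP(R_n\le bn)}\longrightarrow e^{\mu x-\lambda t},\qquad t,x\in\R,
\]
where $\lambda$ and $\mu$ are the Lagrange multipliers of the variational problem. From this we obtain the joint limit law of the centre, the two ends of the path and the difference $bn-R_n$.

The ratio limit comes from cutting out a piece of the path at a uniformly chosen time and replacing it by a bridge of another duration. Because the time is random, the law of the piece can be identified from large deviation estimates alone, while the replacement gives an exact counting identity. The idea of deriving ratio limits from local replacements goes back to Kesten's work on self-avoiding walks~\cite{K}. We then cut off the ends of the path. This gives a fixed point equation for the position of the starting point relative to the centre, and the equation decides both tightness and the limit law.

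Section~\ref{sec:profile} collects what we need about the variational problem. The main results, Theorems~\ref{thm:ratio}--\ref{thm:escape}, are stated in Section~\ref{sec:results}. Section~\ref{sec:lln} contains three preparatory laws of large numbers. We prove the ratio limit theorem in Section~\ref{sec:ratio} and the other two theorems in Section~\ref{sec:centre}. Appendix~\ref{sec:app} treats a uniqueness question that arises only when $d\ge5$.

\section{The optimal profile}\label{sec:profile}

Throughout the paper $d\ge3$ and $b\in(0,\kappa)$ are fixed, and
\[
N=n^{1/d},\qquad M=n/N^2,\qquad L_n=\frac1n\sum_{0\le k<n}\delta_{S_k/N}.
\]
For $\psi\in H^1(\R^d)$ we put
\[
\cE(\psi)=\frac1{2d}\int|\nabla\psi|^2,\qquad D(\psi)=\int\big(\kappa\psi^2-1+e^{-\kappa\psi^2}\big).
\]
The last constraint in~\eqref{eq:I} then reads $D(\psi)\ge\kappa-b$.

\subsection{Large deviations modulo shifts}
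The space $\cX$ of~\cite{MV} consists of the at most countable collections $\{\tilde\alpha_i\}$ of shift orbits of sub-probability measures on $\R^d$, with total mass at most one. Convergence in $\cX$ means convergence of $\sum_i\int f\,\dd\alpha_i^{\otimes k}$ for all $k\ge2$ and all continuous, translation invariant $f$ that vanish as $\max|x_i-x_j|\to\infty$.

We use the following fact from the proof of~\cite[Theorem~3.2]{MV}. Suppose that the orbits of probability measures $\nu_n$ converge to a collection made of a single orbit $\tilde\alpha$. Then suitable shifts $\nu_n'$ of $\nu_n$ split into a part that converges weakly to $\alpha$ and a part whose mass on unit balls tends to zero uniformly. In particular,
\begin{equation}\label{eq:MV}
\sup_{y\in\R^d}\Big|\int f(x-y)\,(\nu_n'-\alpha)(\dd x)\Big|\longrightarrow0,\qquad f\in C_0(\R^d).
\end{equation}

Let $\tilde L_{n,\gep}$ be the orbit of the empirical measure of the points $S_k/N$, where $k<n$ runs over the multiples of $\lfloor\gep N^2\rfloor$. We write $\{\psi_i^2\}$ for the element of $\cX$ whose components have densities $\psi_i^2$, with $0\le\psi_i\in H^1(\R^d)$.

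\begin{theorem}[Erhard and Poisat {\cite[Section~1.4]{EP2}}]\label{thm:EP}
For every $b'\in(0,\kappa)$ and every closed set $\mathcal C\subseteq\cX$,
\begin{multline*}
\limsup_{\gep\to0}\limsup_{n\to\infty}\frac1M\log\bP\big(R_n\le b'n,\ \tilde L_{n,\gep}\in\mathcal C\big)\\
\le-\inf\Big\{\sum_i\cE(\psi_i)\colon\{\psi_i^2\}\in\mathcal C,\ \sum_iD(\psi_i)\ge\kappa-b'\Big\}.
\end{multline*}
\end{theorem}

\subsection{The variational problem}
Uniqueness of the minimizer is proved in~\cite{EP2} for the values of $b$ mentioned in the introduction. We need it for every $b$, together with stability, so we include a proof. As in~\cite{EP2}, it rests on a theorem of Serrin and Tang.

\begin{proposition}\label{pr:var}
There is $b_c\in(0,\kappa]$, equal to $\kappa$ if $d\in\{3,4\}$, with the following property. For every $b\in(0,\kappa)$ there are constants $0<\lambda\le\kappa\mu$ and a positive, radially non-increasing function $\phi\in H^1\cap C_0$, with bounded derivatives of all orders, such that:
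\begin{enumerate}
\item $\cE(\phi)=I(b)$ and
\begin{equation}\label{eq:EL}
\frac1{2d}\Delta\phi+(\lambda-\mu v)\phi=0,\qquad\text{where } v:=\kappa e^{-\kappa\phi^2}.
\end{equation}
\item If $b<b_c$, then $\|\phi\|_2=1$, $\lambda<\kappa\mu$ and $\phi\in L^1$. If $b\ge b_c$, then $\|\phi\|_2^2=\frac{\kappa-b}{\kappa-b_c}$, $\lambda=\kappa\mu$ and $\phi\notin L^1$.
\item $I(b+\eta)\ge I(b)-\mu\eta-o(\eta)$ as $\eta\downarrow0$.
\item Every sequence of collections $\{\psi_i^2\}\in\cX$ with $\sum_iD(\psi_i)\ge\kappa-b-o(1)$ and $\sum_i\cE(\psi_i)\le I(b)+o(1)$ converges to $\{\phi^2\}$.
\end{enumerate}
\end{proposition}

For $d\ge5$ we have $b_c<\kappa$, since~\eqref{eq:I} then has no minimizer when $b$ is close to $\kappa$ \cite[Theorem~5]{BBH}.

\begin{proof}[Proof of Proposition~\ref{pr:var}]
Let $\gamma=d/(d-2)$. For $\omega\in[0,\kappa)$, let $K(\omega)$ be the best constant in
\begin{equation}\label{eq:K}
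D(\psi)-\omega\|\psi\|_2^2\le K(\omega)\,\cE(\psi)^\gamma,\qquad\psi\in H^1.
\end{equation}
This is the problem of Berestycki and Lions~\cite{BL}. It is invariant under dilations. The function $K$ is positive and convex, and it is finite on $(0,\kappa)$ by Sobolev's inequality. We call a non-zero $\psi\ge0$ \emph{extremal} if it gives equality.

\textbf{Step 1. Compactness.} Assume $K(\omega)<\infty$. Let $\psi_j\ge0$ be bounded in $L^2$, with $\cE(\psi_j)\to E>0$, and suppose the left side of~\eqref{eq:K} tends to $K(\omega)E^\gamma$. Since $D(\psi)\le C\|\psi\|_p^p$ for some $p\in(2,2\gamma)$, the sequence does not vanish in $L^p$. By~\cite{Lieb}, after shifts a subsequence converges weakly in $H^1$ and a.e.\ to some $\psi\ne0$.

By~\cite{BrL}, each of $\cE$, $D$ and $\|\cdot\|_2^2$ splits, up to $o(1)$, into its values at $\psi$ and at $\psi_j-\psi$. Applying~\eqref{eq:K} to both gives $E^\gamma\le\cE(\psi)^\gamma+(E-\cE(\psi))^\gamma$. Hence $\cE(\psi_j-\psi)\to0$, and by interpolation $D(\psi_j-\psi)\to0$. The splitting now shows that $\psi$ is extremal and that $\omega\|\psi_j-\psi\|_2^2\to0$.

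\textbf{Step 2. Uniqueness.} An extremal $\psi$ solves~\eqref{eq:EL} with
\begin{equation}\label{eq:mult}
\mu=\big(\gamma K(\omega)\cE(\psi)^{\gamma-1}\big)^{-1},\qquad\lambda=\mu(\kappa-\omega).
\end{equation}
By elliptic regularity it is positive and analytic, lies in $C_0$, and has bounded derivatives. Its symmetric decreasing rearrangement is also extremal, hence analytic, and so has a critical set of measure zero. By~\cite{BZ}, $\psi$ is a translate of its rearrangement.

If $\omega>0$, then $\psi$ decays exponentially, and a dilate of it solves $\Delta u+f(u)=0$ with $f(s)=s(\kappa-\omega-\kappa e^{-\kappa s^2})$. By~\cite[Theorem~1]{ST}, such an equation has at most one positive radial solution vanishing at infinity if, for some $s_0>0$, we have $f\le0$ on $(0,s_0]$, while $f>0$ and $sf'/f$ is non-increasing on $(s_0,\infty)$. Here $sf'/f=1+2y/(ce^y-1)$ with $y=\kappa s^2$ and $c=1-\omega/\kappa$. This decreases because $ce^y(1-y)<1$.

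If $\omega=0$, then $\psi$ is superharmonic, so $\psi(x)\ge c'|x|^{2-d}$ for large $|x|$. Thus $\psi\notin L^1$, and $\psi\in L^2$ forces $d\ge5$. Lemma~\ref{lem:zero} then applies. In both cases the extremal is unique up to shifts and dilations.

\textbf{Step 3. Choice of $\omega$.} For $\omega>0$ let $\psi_\omega$ be the radial extremal with $\cE=1$. It exists by Step~1, since~\eqref{eq:K} for $\omega/2$ bounds maximizing sequences in $L^2$. Put $m_\omega=\|\psi_\omega\|_2^2$. Then $-m_\omega$ is a subgradient of $K$, so $m_\omega$ is locally bounded. By Steps~1 and~2 it is continuous, and $K'=-m$. Define
\[
b(\omega)=\kappa-\frac{D(\psi_\omega)}{m_\omega}=\kappa-\omega-\frac{K(\omega)}{|K'(\omega)|}\in(0,\kappa-\omega).
\]
As $\kappa-b(\omega)$ is the zero of the tangent to $K$ at $\omega$, the function $b(\cdot)$ is continuous and non-increasing. Set $b_c=b(0+)$. If $b<b_c$, choose $\omega>0$ with $b(\omega)=b$.

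Suppose $b_c<\kappa$. Then $|K'|/K$ is bounded near zero, so $K$ and $m$ are bounded there. Since $K(0)=K(0+)$, Step~1 shows that shifts of the $\psi_\omega$ have a weak limit $\psi_0$ which is extremal for $\omega=0$. In particular $d\ge5$. Monotonicity of subgradients gives $m_\omega\le\|\psi_0\|_2^2$. Hence $m_\omega\to\|\psi_0\|_2^2$ and $D(\psi_0)=(\kappa-b_c)\|\psi_0\|_2^2$. If $b\ge b_c$, choose $\omega=0$.

In either case, let $\phi$ be the dilate of $\psi_\omega$ with $D(\phi)=\kappa-b$. Then (2) and~\eqref{eq:EL} hold, and $\kappa-b-\omega=K(\omega)\cE(\phi)^\gamma$.

\textbf{Step 4. Conclusion.} If $\{\psi_i^2\}\in\cX$ and $\sum_iD(\psi_i)\ge\kappa-b'$, then
\begin{equation}\label{eq:chain}
\kappa-b'-\omega\le\sum_i\big(D(\psi_i)-\omega\|\psi_i\|_2^2\big)\le K(\omega)\sum_i\cE(\psi_i)^\gamma.
\end{equation}
Hence $K(\omega)I(b')^\gamma\ge\kappa-b'-\omega$, and in particular $I(b)\ge\cE(\phi)$. For the reverse inequality, use $(\phi^2+\psi^2)^{1/2}$ in~\eqref{eq:I}, where $\|\psi\|_2^2=1-\|\phi\|_2^2$ and $\cE(\psi)$ is arbitrarily small. This proves (1), and (3) follows with~\eqref{eq:mult}.

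In the setting of (4), since $\gamma>1$, \eqref{eq:chain} forces one component $\psi_1$ to satisfy the assumptions of Step~1 with $E=I(b)$, and the others to have total energy $o(1)$. By Steps~1 and~2, $\cE(\psi_1-\phi)\to0$ after shifts. By Sobolev's inequality, $|\psi_1^2-\phi^2|+\sum_{i\ne1}\psi_i^2$ tends to zero in $L^\gamma$. It is also bounded in $L^1$, so its contribution to each test functional on $\cX$ vanishes. This proves (4).
\end{proof}

\section{Limit theorems}\label{sec:results}

Write
\[
p(n,r)=\bP(R_n\le r),\qquad\bQ_{n,r}=\bP(\,\cdot\mid R_n\le r).
\]
A sequence of pairs $(n,r)$ is \emph{admissible} if $n\to\infty$ and $r/n\to b$. All limits are taken along such sequences, and $\phi,v,\lambda,\mu$ are as in Proposition~\ref{pr:var}.

\begin{theorem}[Ratio limit theorem]\label{thm:ratio}
Let $(n,r)$ be admissible and $t,x\in\R$. If
\begin{equation}\label{eq:prime}
n'=n+(t+o(1))N^2,\qquad r'=r+(x+o(1))N^2,
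\end{equation}
then
\[
\frac{p(n',r')}{p(n,r)}\longrightarrow e^{\mu x-\lambda t}.
\]
\end{theorem}

The \emph{centre} $z$ of the walk is the lexicographically first maximizer of
\begin{equation}\label{eq:z}
w\in\Z^d\longmapsto\sum_{0\le k<n}\exp\big(-|S_k-w|^2/N^2\big).
\end{equation}
It satisfies $|z|_\infty\le n$. By Lemma~\ref{lem:tube} below, $z/N$ is, up to $o(1)$, the shift for which $\phi^2$ fits $L_n$. Interpolating $S$ linearly, we view its two ends from the centre:
\[
X^+_s=\frac{S_{sN^2}-z}N,\qquad X^-_s=\frac{S_{n-sN^2}-z}N,\qquad 0\le s\le M.
\]

For a path $X\in C([0,T];\R^d)$, let $A(X)=\int_0^Tv(X_s)\,\dd s$. Under $\mathbf P_y$, let $B$ be Brownian motion with generator $\frac1{2d}\Delta$, started at $y$. By~\eqref{eq:EL}, the densities
\[
\frac{\dd\mathbf P_y^\phi}{\dd\mathbf P_y}\Big|_{[0,T]}=\frac{\phi(B_T)}{\phi(y)}\,e^{\lambda T-\mu A(B)}
\]
define the diffusion with generator $\frac1{2d}\Delta+\frac1d\nabla\log\phi\cdot\nabla$. Its transition density is positive, so its finite invariant measures are the multiples of $\phi^2(y)\dd y$.

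\begin{theorem}[Law of the centre and of the path]\label{thm:centre}
Assume $b<b_c$, which is no restriction if $d\in\{3,4\}$. Let $\pi(\dd y)=\phi(y)\dd y/\|\phi\|_1$ and let $(n,r)$ be admissible. The following hold under $\bQ_{n,r}$.
\begin{enumerate}
\item The law of $\big(X^+,X^-,(r-R_n)/N^2\big)$ converges to $\mathbf P^\phi_\pi\otimes\mathbf P^\phi_\pi\otimes\mathrm{Exp}(\mu)$, for the locally uniform topology on paths.
\item If $Z,Z'$ are independent with law $\pi$, then, for the weak topology on probability measures,
\[
\big(z/N,\ L_n,\ S_n/N\big)\Longrightarrow\big(Z,\ \phi^2(y-Z)\dd y,\ Z+Z'\big).
\]
\item Let $T>0$ and $\ell=2\lfloor TN^2/2\rfloor$. The density of $(S_0,\dots,S_\ell)$ with respect to its law under $\bP$ differs by $o(1)$ in $L^1(\bP)$ from
\[
\frac1{\|\phi\|_1}\int_{\R^d}\phi\Big(\frac{S_\ell}N-y\Big)\exp\Big(\lambda T-\frac\mu{N^2}\sum_{k<\ell}v\Big(\frac{S_k}N-y\Big)\Big)\dd y.
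\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Escape of the centre]\label{thm:escape}
Assume $d\ge5$ and $b\ge b_c$, and let $(n,r)$ be admissible. Under $\bQ_{n,r}$, $|z|/N\to\infty$ in probability and $(r-R_n)/N^2$ converges in law to $\mathrm{Exp}(\mu)$. With $\ell$ as above, the total variation distance between the laws of $(S_0,\dots,S_\ell)$ under $\bQ_{n,r}$ and under $\bP$ tends to zero.
\end{theorem}

\begin{remark}
At $b=b_c$ the profile $\phi^2$ has mass one. So $L_n$ converges weakly modulo shifts, and yet it is not tight. Convergence in $\cX$ to the orbit of a probability measure therefore does not imply that the centre stays at a bounded distance.
\end{remark}

\begin{remark}
By~\eqref{eq:mult}, $\lambda=\mu b+(1-\frac2d)I(b)$. Theorem~\ref{thm:ratio} with $x=0$ shows that, given $R_n\le r$, the additional time needed for the range to exceed $r$, divided by $N^2$, converges to $\mathrm{Exp}(\lambda)$. We do not determine the prefactor of $p(n,r)$ itself.
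\end{remark}

The proofs have three parts: laws of large numbers under $\bQ_{n,r}$ (Lemmas~\ref{lem:tube}--\ref{lem:new}), a weighted ratio limit theorem (Proposition~\ref{pr:ratio}), and the fixed point equation~\eqref{eq:fixed}.

\section{Laws of large numbers}\label{sec:lln}

In this section $(n,r)$ is admissible, and limits of random variables are in $\bQ_{n,r}$-probability. By~\eqref{eq:LDP} and the continuity of $I$,
\begin{equation}\label{eq:rough}
p(n,r)=e^{-(I(b)+o(1))M}.
\end{equation}
Let $\Pi$ be the transition operator of $S$, let $q_j(x)=\bP(S_j=x)$, and let $G=\sum_jq_j$. We use standard estimates on these from~\cite{LL}. In particular, $G(x)\le C(1+|x|)^{2-d}$ gives
\begin{equation}\label{eq:green}
\sum_{y\in\Lambda}G(y-x)\le C|\Lambda|^{2/d},\qquad x\in\Z^d,\ \Lambda\subseteq\Z^d.
\end{equation}
The right side is $o(N^2)$ when $|\Lambda|=O(N^2)$.

\begin{lemma}[Occupation measure]\label{lem:tube}
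For every $f\in C_0(\R^d)$,
\begin{equation}\label{eq:tube}
\sup_{y\in\R^d}\Big|\frac1n\sum_{k<n}f\Big(\frac{S_k-z}N-y\Big)-\int f(x-y)\phi^2(x)\,\dd x\Big|\longrightarrow0.
\end{equation}
Moreover, $z$ moves by $o(N)$ if any $O(N^2)$ points are added to or removed from the sum~\eqref{eq:z}, or if $N$ is replaced there by $(1+o(1))N$.
\end{lemma}

\begin{lemma}[Pieces of the path]\label{lem:pieces}
Let $\ell/N^2\to T>0$, and put $X^u_s=(S_{u+s\ell/T}-z)/N$ for $s\in[0,T]$. Let $g$ be a bounded continuous function on $C([0,T];\R^d)$ that vanishes when $|X_0|$ is large. Then
\[
\frac1n\sum_{0\le u\le n-\ell}g(X^u)\longrightarrow\int\mathbf E^\phi_y[g]\,\phi^2(y)\,\dd y.
\]
\end{lemma}

\begin{lemma}[New sites]\label{lem:new}
Let $\cV=\Z^d\setminus\cR_n$ and $\ell=O(N^2)$. Let $\bE'_x$ denote the expectation over an independent simple random walk $S'$ started at $x$. Then
\[
\frac1{N^2}\sup_{x\in\Z^d}\bE'_x\bigg|\,\big|\cV\cap\{S'_0,\dots,S'_\ell\}\big|-\sum_{k<\ell}v\Big(\frac{S'_k-z}N\Big)\bigg|\longrightarrow0.
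\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tube}]
Let $\mathcal O$ be an open neighbourhood of $\{\phi^2\}$ in $\cX$. By Proposition~\ref{pr:var}(4), for some $b'>b$ the infimum in Theorem~\ref{thm:EP}, with $\mathcal C=\mathcal O^c$, exceeds $I(b)$. By~\eqref{eq:rough}, $\bQ_{n,r}(\tilde L_{n,\gep}\notin\mathcal O)\to0$ for all small $\gep$.

The bounded Lipschitz distance between the skeleton measure and $L_n$ is at most $o(1)$ plus the average of the rescaled oscillations of the blocks, truncated at $2$. These are about $M/\gep$ independent variables with mean $O(\sqrt\gep)$. For $\delta>0$ and small $\gep$, Hoeffding's inequality shows that the distance exceeds $\delta$ with $\bP$-probability at most $e^{-c\delta^2M/\gep}$. This is negligible compared with $p(n,r)$.

Letting $\gep\to0$ slowly and using~\eqref{eq:MV}, we obtain~\eqref{eq:tube} with some random point $z^*$ in place of $z$. Now take $f(x)=e^{-|x|^2}$. The function $f*\phi^2$ vanishes at infinity and has a unique maximum, at the origin. So every maximizer of a function that is uniformly within $o(n)$ of~\eqref{eq:z} lies within $o(N)$ of $z^*$. Both claims follow.
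\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pieces}]
We compare with a tilted walk, in the spirit of~\cite{Li}. Fix $\delta,\eta>0$. For $w\in\Z^d$ let $f_w(x)=\phi((x-w)/N)+\eta$. Let $\bP^w$ be the law of the chain started at the origin that jumps from $x$ to a neighbour $y$ with probability $f_w(y)/(2d\,\Pi f_w(x))$. On the first $n$ steps,
\[
\frac{\dd\bP^w}{\dd\bP}=\frac{f_w(S_n)}{f_w(S_0)}\prod_{k<n}\frac{f_w}{\Pi f_w}(S_k).
\]
By Taylor's formula, uniformly in $x$ and $w$,
\[
N^2\log\frac{f_w}{\Pi f_w}(x)=W_\eta\Big(\frac{x-w}N\Big)+o(1),\qquad W_\eta:=\frac{(\lambda-\mu v)\phi}{\phi+\eta}\in C_0(\R^d).
\]
By~\eqref{eq:EL}, $\int W_\eta\phi^2\to\cE(\phi)=I(b)$ as $\eta\to0$. Lemma~\ref{lem:tube} therefore gives numbers $\delta_\eta\to0$ such that, with $\bQ_{n,r}$-probability tending to one, the density above at $w=z$ is at least $e^{(I(b)-\delta_\eta)M}$.

Define $X^{u,w}$ like $X^u$, with $w$ in place of $z$. Let $\mathcal B_w$ be the event
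\[
\Big|\sum_{0\le u\le n-\ell}\big(g(X^{u,w})-\bE^w[g(X^{u,w})\mid S_u]\big)\Big|>\delta n.
\]
Azuma's inequality along each residue class modulo $\ell$ gives $\bP^w(\mathcal B_w)\le2\ell e^{-c\delta^2M}$, with $c$ independent of $\eta$. Summing over the values of $z$ and using~\eqref{eq:rough},
\[
\bQ_{n,r}(\mathcal B_z)\le o(1)+2\ell(2n+1)^de^{(\delta_\eta-c\delta^2+o(1))M}.
\]
This tends to zero if $\eta$ is small.

By Donsker's theorem, the conditional expectation above equals $g_\eta((S_u-w)/N)+o(1)$ uniformly, where
\[
g_\eta(y)=\mathbf E_y\Big[g(B)\,\frac{\phi(B_T)+\eta}{\phi(y)+\eta}\,e^{\int_0^TW_\eta(B_s)\dd s}\Big]
\]
is continuous with compact support. Apply Lemma~\ref{lem:tube} to $g_\eta$, and then let $\eta\to0$ and $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:new}]
\textbf{Step 1. A martingale identity.} Fix $\gep\in(0,1)$ and put
\[
\theta=1-\frac1{\gep N^2},\qquad\rho=(1-\theta)\sum_{j\ge0}\theta^jq_j,\qquad h=\frac\rho{\rho(0)}.
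\]
Thus $\rho$ is a probability on $\Z^d$, with $\rho\le G/(\gep N^2)$. We have $h(0)=1$ and $\|h\|_1\le\gep N^2$. Off the origin, $h\le\min(1-\kappa,G)$ and
\[
\Pi h=h/\theta=h+\kappa_N\rho,\qquad\text{with }\kappa_N\to1/G(0)=\kappa.
\]
For unit vectors $e,e'$ one has $\|q_j(\cdot-e)-q_j(\cdot-e')\|_1\le C(j+1)^{-1/2}$. Since also $\|\Pi\rho-\rho\|_1\le2(1-\theta)$, we get
\begin{equation}\label{eq:grad}
\|h(\cdot-e)-\Pi h\|_1\le C\sqrt\gep\,N,\qquad\|\rho(\cdot-e)-\rho\|_1\le\frac C{\sqrt\gep\,N}.
\end{equation}
By the central limit theorem and the second bound, $N^d\rho(\lfloor N\cdot\rfloor)$ converges in $L^1(\R^d)$ to the density $\rho_\gep$ of $B$ at an independent exponential time of mean $\gep$.

Let $U_k(x)=\ind_{\{x\notin\cR_k\}}$ and $Y_k(x)=U_k(x)(1-h(x-S_k))$. Since $h(0)=1$, we have $Y_{k+1}(x)=U_k(x)(1-h(x-S_{k+1}))$. Therefore
\begin{equation}\label{eq:mart}
Y_k(x)-Y_{k+1}(x)=\kappa_NU_k(x)\rho(x-S_k)+U_k(x)\xi_k(x),
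\end{equation}
where $\xi_k(x)=h(x-S_{k+1})-\Pi h(x-S_k)$. These are martingale differences under $\bP$, and $\|\xi_k\|_1\le C\sqrt\gep N$ by~\eqref{eq:grad}.

\textbf{Step 2. The density of holes.} We show that, for $f\in C_c(\R^d)$,
\begin{equation}\label{eq:holes}
\frac1n\sum_{x\in\cV}\big(fe^{\kappa\phi^2}\big)\Big(\frac{x-z}N\Big)\longrightarrow\int f.
\end{equation}
Put $\zeta=-\log(1-\kappa_N\rho/(1-h))$ off the origin, and $\zeta(0)=0$. The bounds of Step~1 give $\max\zeta\to0$ and $\|\zeta-\kappa\rho\|_1\to0$. Let $H_k(x)=\sum_{j<k}\zeta(x-S_j)$. By Lemma~\ref{lem:tube},
\begin{equation}\label{eq:H}
H_n(z+\lfloor N\cdot\rfloor)\longrightarrow\kappa\,\phi^2*\rho_\gep\qquad\text{in }L^1_{\rm loc}(\R^d).
\end{equation}

By~\eqref{eq:mart}, $Y_k(x)e^{H_k(x)}$ is a martingale with increments $-e^{H_{k+1}(x)}U_k(x)\xi_k(x)$. Stop it when $H_k(x)$ exceeds $\kappa\phi(0)^2+1$, and call the result $m_k(x)$. It is bounded uniformly in $\gep$, for large $n$. By Azuma's inequality, for $w\in\Z^d$ and $\delta>0$,
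\[
\bP\Big(\Big|\sum_xf\Big(\frac{x-w}N\Big)\big(m_n(x)-m_0(x)\big)\Big|>\delta n\Big)\le2e^{-c\delta^2M/\gep}.
\]
For small $\gep$, a union bound and~\eqref{eq:rough} show that this event, at $w=z$, has vanishing $\bQ_{n,r}$-probability.

By~\eqref{eq:H}, only $o(n)$ of the relevant martingales are stopped. Since $\|h\|_1=o(n)$, we may replace $m_0$ by $1$ and $m_n$ by $U_n\exp(\kappa\phi^2*\rho_\gep((\cdot-z)/N))$, with a total error $o(n)$. Letting $\gep\to0$ and then $\delta\to0$ proves~\eqref{eq:holes}.

\textbf{Step 3. Conclusion.} For fixed $\gep$ we claim that
\begin{equation}\label{eq:unif}
\sup_{x\in\Z^d}\Big|\kappa(\ind_\cV*\rho)(x)-(v*\rho_\gep)\Big(\frac{x-z}N\Big)\Big|\longrightarrow0.
\end{equation}
For bounded $|x-z|/N$ this follows from~\eqref{eq:holes} and the $L^1$ convergence to $\rho_\gep$. For large $|x-z|/N$ both terms are close to $\kappa$. Indeed, by~\eqref{eq:green}, for any $L$,
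\[
1-(\ind_\cV*\rho)(x)\le\sum_{|y|>LN}\rho(y)+\frac C\gep\Big(\frac{|\{y\in\cR_n\colon|y-x|\le LN\}|}n\Big)^{2/d},
\]
and the last term is uniformly small by~\eqref{eq:tube}.

Now write~\eqref{eq:mart} for $S'$, and sum over $k<\ell$ and $x\in\cV$. The left side gives $|\cV\cap\{S'_0,\dots,S'_\ell\}|+O(\gep N^2)$. The martingale term has $L^2$ norm $O(\sqrt\gep N^2)$. In the remaining term, replacing $U_k$ by $1$ costs $O(\ell^{2/d}/\gep)=o(N^2)$, by~\eqref{eq:green}. What is left is $\kappa_N\sum_{k<\ell}(\ind_\cV*\rho)(S'_k)$. We conclude by~\eqref{eq:unif}, since $v*\rho_\gep\to v$ uniformly as $\gep\to0$.
\end{proof}

\section{The ratio limit theorem}\label{sec:ratio}

We prove a version of Theorem~\ref{thm:ratio} that keeps track of the ends of the path. Let $\bar\R^d=\R^d\cup\{\infty\}$ be the one-point compactification. For continuous $F\colon\bar\R^d\times\bar\R^d\to[1,2]$, put
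\[
p_F(n,r)=\bE\big[F(X_0^+,X_0^-)\,;\,R_n\le r\big].
\]

\begin{proposition}\label{pr:ratio}
Let $(n,r)$ be admissible, and let $(n',r')$ satisfy~\eqref{eq:prime} with $n'-n$ even. Then $p_F(n',r')/p_F(n,r)\to e^{\mu x-\lambda t}$.
\end{proposition}

The proof rests on two lemmas. Set $x_0=(\kappa-v(0))/4>0$.

\begin{lemma}[Exchange of a piece]\label{lem:exchange}
In the setting of Proposition~\ref{pr:ratio}, assume that $|t|,|x|\le x_0$ and that
\begin{equation}\label{eq:apriori}
p(n,r+N^2)=O(p(n,r)).
\end{equation}
Then $\liminf p_F(n',r')/p_F(n,r)\ge e^{\mu x-\lambda t}$.
\end{lemma}

\begin{lemma}[A priori bound]\label{lem:apriori}
Every admissible sequence satisfies~\eqref{eq:apriori}.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
\textbf{Step 1. A test function.} Let $\Omega$ be the space of pairs $(X,X')$ of continuous paths, of durations $1$ and $1+t$, that have the same starting point and the same endpoint. Let $\mathbf W^T_{y,y'}$ be the bridge measure of $B$ from $y$ to $y'$ in time $T$, with total mass equal to the transition density. The measure
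\[
\Theta=\iint\phi(y)\phi(y')\,\mathbf W^1_{y,y'}\otimes\mathbf W^{1+t}_{y,y'}\,\dd y\,\dd y'
\]
has full support in $\Omega$.

The function $A(X')-A(X)$ is continuous on the connected space $\Omega$. Its supremum is $(1+t)\kappa-v(0)\ge3x_0$, and its infimum is $(1+t)v(0)-\kappa\le-3x_0$. So, given $\eta\in(0,x_0/2)$, there is a Lipschitz function $g\colon\Omega\to[0,1]$ with $\int g\,\dd\Theta>0$ that vanishes unless both paths stay in the ball of some fixed radius $L$ and
\begin{equation}\label{eq:supp}
x-2\eta<A(X')-A(X)<x-\eta.
\end{equation}

\textbf{Step 2. A counting identity.} Let $\ell=\lfloor N^2\rfloor$ and $\ell'=\ell+n'-n$. A \emph{frame} $\sigma$ consists of an integer $u\in[0,n-\ell]$, a nearest-neighbour path of $u$ steps from the origin, and a second such path of $n-\ell-u$ steps with an arbitrary starting point. Let $y_\sigma$ be the vector from the end of the first path to the start of the second. A \emph{filling} is a path joining these two points. There are $(2d)^jq_j(y_\sigma)$ fillings with $j$ steps.

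A filling $\beta$ with $\ell$ steps turns $\sigma$ into a walk with $n$ steps, and a filling $\beta'$ with $\ell'$ steps turns it into a walk with $n'$ steps. We write $R(\sigma,\beta)$ and $R(\sigma,\beta')$ for the numbers of sites they visit. Let $\hat z$ be the centre computed from the points of $\sigma$ alone. Let $(X,X')\in\Omega$ be the two fillings, seen from $\hat z$ and rescaled. Let $\hat F$ be the value of $F$ at the two ends of the walk, also seen from $\hat z$.

Define a law $\hat\bQ$ on triples $(\sigma,\beta,\beta')$ as follows. Sample a walk from $\bQ_{n,r}$, cut it into $(\sigma,\beta)$ at a uniform $u$, and choose $\beta'$ uniformly. Define $\hat\bQ'$ in the same way, starting from $\bQ_{n',r'}$ and choosing $\beta$ uniformly. Only frames with $|y_\sigma|\le2LN$ will matter. For these, fillings of both lengths exist, because $\ell'-\ell$ is even.

Since $n+\ell'=n'+\ell$, every triple with $R(\sigma,\beta)\le r$ and $R(\sigma,\beta')\le r'$ satisfies
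\[
p(n,r)\,q_{\ell'}(y_\sigma)\,\hat\bQ(\sigma,\beta,\beta')=\frac{(2d)^{-n-\ell'}}{n-\ell+1}=p(n',r')\,q_\ell(y_\sigma)\,\hat\bQ'(\sigma,\beta,\beta').
\]
Multiplying by $N^d\hat Fg(X,X')$ and summing gives
\begin{equation}\label{eq:count}
p(n,r)\,\hat\bQ\big[N^dq_{\ell'}(y_\sigma)\hat Fg\,;\,R(\sigma,\beta')\le r'\big]\le p(n',r')\,\hat\bQ'\big[N^dq_\ell(y_\sigma)\hat Fg\big].
\end{equation}
Both integrands are uniformly bounded.

\textbf{Step 3. The new walk satisfies its constraint.} Call a filling of $\sigma$ \emph{bad} if $|y_\sigma|\le2LN$ and the number of its sites outside $\sigma$, divided by $N^2$, differs by more than $\eta/3$ from the value of $A$ on its rescaled path.

The fresh filling $\beta'$ is bad with $\hat\bQ$-probability $o(1)$. Indeed, fix $\delta>0$. When $|y_\sigma|\le2LN$, the local limit theorem shows that the first $\lfloor(1-\delta)\ell'\rfloor$ steps of $\beta'$ have a density bounded by $C(\delta,L)$ with respect to simple random walk. So Lemma~\ref{lem:new} applies to them. The remaining steps change both quantities by $O(\delta)$. Replacing $\cV$ by the complement of $\sigma$ has a negligible effect by~\eqref{eq:green}, and replacing $z$ by $\hat z$ has a negligible effect by Lemma~\ref{lem:tube}.

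The original filling $\beta$ is not uniform given $\sigma$, and this is where we use~\eqref{eq:apriori}. Let $\beta''$ be a fresh uniform filling with $\ell$ steps. If the walk is sampled from $\bP$, then $\beta$ and $\beta''$ are exchangeable given $\sigma$. Moreover, $R(\sigma,\beta)\le r$ implies $R(\sigma,\beta'')\le r+N^2$. Hence
\[
\hat\bQ(\beta\text{ is bad})\le\frac{p(n,r+N^2)}{p(n,r)}\,\bQ_{n,r+N^2}(\beta''\text{ is bad})\longrightarrow0,
\]
by the previous paragraph applied to the admissible sequence $(n,r+N^2)$.

If neither filling is bad and $g>0$, then~\eqref{eq:supp} gives
\[
R(\sigma,\beta')\le R(\sigma,\beta)+(x-\eta/3)N^2\le r'
\]
for large $n$. So the event on the left of~\eqref{eq:count} can be dropped, changing the expectation by $o(1)$.

\textbf{Step 4. Passing to the limit.} By the local limit theorem and the invariance principle for bridges, the conditional expectation of $N^dq_{\ell'}(y_\sigma)g(X,X')$ given $(\sigma,\beta)$ is
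\[
2\int g(X,X')\,\mathbf W^{1+t}_{X_0,X_1}(\dd X')+o(1),
\]
uniformly. The main term is a bounded, uniformly continuous function of $X$ that vanishes for $|X_0|>L$. We may thus replace $\hat z$ by $z$, both there and in $\hat F$. After this, $\hat F$ no longer depends on $u$. Averaging over $u$ with Lemma~\ref{lem:pieces}, we find that the left side of~\eqref{eq:count} is $(2a+o(1))p_F(n,r)$. In the same way the right side is $(2a'+o(1))p_F(n',r')$. Here
\[
a=\int e^{\lambda-\mu A(X)}g\,\dd\Theta,\qquad a'=\int e^{\lambda(1+t)-\mu A(X')}g\,\dd\Theta.
\]
By~\eqref{eq:supp}, $a/a'\ge e^{\mu(x-2\eta)-\lambda t}$. It remains to let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
For $j\ge0$ let $c_j=p(n,r+(j+1)N^2)/p(n,r+jN^2)$. By~\eqref{eq:LDP} and Proposition~\ref{pr:var}(3), for every small $\eta>0$,
\[
\prod_{j<\eta M}c_j\le e^{(2\mu\eta+o(1))M}.
\]
So the smallest index $J$ with $c_J\le e^{3\mu}$ satisfies $J=o(M)$. Put $r_*=r+JN^2$. The sequence $(n,r_*)$ is admissible and satisfies~\eqref{eq:apriori}.

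Fix an integer $m\ge1/x_0$. We claim that, for $0\le i\le m$,
\[
\liminf\frac{p(n,r_*-iN^2/m)}{p(n,r_*)}\ge e^{-\mu i/m}.
\]
If this holds for $i$, then $(n,r_*-iN^2/m)$ satisfies~\eqref{eq:apriori}, because $p(n,\cdot)$ is non-decreasing. Lemma~\ref{lem:exchange} with $F=1$, $t=0$ and $x=-1/m$ then gives the claim for $i+1$.

Suppose that $J\ge1$ along a subsequence. The case $i=m$ gives $\limsup c_{J-1}\le e^\mu$ along it, which contradicts the minimality of $J$. Thus $J=0$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:ratio} and Theorem~\ref{thm:ratio}]
By Lemma~\ref{lem:apriori}, we can apply Lemma~\ref{lem:exchange} both from $(n,r)$ to $(n',r')$ and from $(n',r')$ to $(n,r)$. This proves the proposition for $|t|,|x|\le x_0$. The general case follows in finitely many steps. The theorem is the case $F=1$, where the parity condition can be dropped because $p(\cdot,r)$ is non-increasing.
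\end{proof}

\section{From the ratio limit to the law of the centre}\label{sec:centre}

\begin{proof}[Proof of Theorems~\ref{thm:centre} and~\ref{thm:escape}]
By compactness we may pass to a subsequence along which the law of $(X_0^+,X_0^-)$ under $\bQ_{n,r}$ converges to a probability $\nu$ on $\bar\R^d\times\bar\R^d$. The limits found below will not depend on the subsequence.

\textbf{Step 1. Removing the ends.} Fix $T_+,T_-\ge0$. Put $\ell_\pm=2\lfloor T_\pm N^2/2\rfloor$ and $n'=n-\ell_+-\ell_-$. By Proposition~\ref{pr:ratio}, for $x\ge0$,
\[
\frac{p_F(n',r-xN^2)}{p(n',r)}\longrightarrow e^{-\mu x}\,\nu(F).
\]
Therefore, under $\bQ_{n',r}$,
\begin{equation}\label{eq:slack}
\big(X_0^+,X_0^-,(r-R_{n'})/N^2\big)\Longrightarrow\nu\otimes\mathrm{Exp}(\mu),
\end{equation}
with the same measure $\nu$.

Split a walk with $n$ steps into its first $\ell_+$ steps, a core with $n'$ steps, and its last $\ell_-$ steps. Read outwards from the core, the two arms are simple random walks under $\bP$, independent of each other and of the increments of the core. Let $\mathcal N$ be the number of their sites outside the core. Since $R_n$ is the number of sites of the core plus $\mathcal N$, every bounded function $\Psi$ of the walk satisfies
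\begin{equation}\label{eq:cavity}
\bQ_{n,r}[\Psi]=\frac{p(n',r)}{p(n,r)}\,\big(\bQ_{n',r}\otimes\bP\otimes\bP\big)\big[\Psi\,;\,\mathcal N\le r-R_{n'}\big].
\end{equation}
The prefactor converges to $e^{\lambda(T_++T_-)}$.

Consider the product measure on the right. By Lemma~\ref{lem:tube}, the centres of the core and of the whole walk differ by $o(N)$. By~\eqref{eq:green}, the arms share $o(N^2)$ sites. So Lemma~\ref{lem:new} gives
\begin{equation}\label{eq:arms}
\mathcal N/N^2=A(B^+)+A(B^-)+o(1)\qquad\text{in probability},
\end{equation}
where $B^\pm$ are the rescaled arms seen from the centre. They converge to independent Brownian motions whose starting points have law $\nu$. Here a path started at $\infty$ stays there, and we set $v(\infty)=\kappa$, which makes $v$ continuous on $\bar\R^d$.

By~\eqref{eq:slack} and~\eqref{eq:arms}, in the limit the indicator in~\eqref{eq:cavity} has conditional expectation $e^{-\mu A(B^+)-\mu A(B^-)}$ given the arms. By the memoryless property, on that event $(r-R_n)/N^2$ is again $\mathrm{Exp}(\mu)$ in the limit, independently of the arms.

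\textbf{Step 2. The fixed point equation.} Define
\[
\mathcal P_Tf(y)=\mathbf E_y\big[f(B_T)e^{\lambda T-\mu A(B)}\big]\quad(y\in\R^d),\qquad\mathcal P_Tf(\infty)=e^{(\lambda-\kappa\mu)T}f(\infty).
\]
Taking for $\Psi$ a continuous function of $(X_0^+,X_0^-)$ in~\eqref{eq:cavity}, we obtain
\begin{equation}\label{eq:fixed}
\nu=\nu\,(\mathcal P_{T_+}\otimes\mathcal P_{T_-}),\qquad T_+,T_-\ge0.
\end{equation}
Let $T_-=0$. For each Borel set $\Lambda\subseteq\bar\R^d$, the measure $\nu_\Lambda=\nu(\cdot\times\Lambda)$ is invariant under $(\mathcal P_T)$. Since $\mathcal P_T(\phi f)(y)=\phi(y)\mathbf E^\phi_y[f(B_T)]$, the measure $\phi\,\nu_\Lambda$ on $\R^d$ is finite and invariant for the diffusion. It is therefore a multiple of $\phi^2(y)\dd y$, so that
\begin{equation}\label{eq:eigen}
\nu_\Lambda(\dd y)=c_\Lambda\,\phi(y)\,\dd y\qquad\text{on }\R^d.
\end{equation}

If $b<b_c$, then $\lambda<\kappa\mu$, and invariance forces $\nu_\Lambda(\{\infty\})=0$. Thus $\nu_\Lambda$ is a multiple of $\pi$ for every $\Lambda$. The same holds in the second coordinate, and so $\nu=\pi\otimes\pi$.

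If $b\ge b_c$, then $\phi\notin L^1$, so $c_\Lambda=0$ in~\eqref{eq:eigen}. Thus $\nu=\delta_{(\infty,\infty)}$. Since $X_0^+=-z/N$, this proves that $|z|/N\to\infty$.

\textbf{Step 3. The path.} Let $b<b_c$. By Steps~1 and~2, the three variables in Theorem~\ref{thm:centre}(1) are asymptotically independent, and the third is $\mathrm{Exp}(\mu)$ in the limit. The path $X^\pm$ is the corresponding arm run backwards. So, for bounded continuous $g$ on $C([0,T];\R^d)$, the limit of $\bQ_{n,r}[g(X^\pm)]$ is
\[
\int\mathbf E_y\big[g(B_{T-\cdot})e^{\lambda T-\mu A(B)}\big]\pi(\dd y)=\int\mathbf E_y\big[g(B)e^{\lambda T-\mu A(B)}\phi(B_T)\big]\frac{\dd y}{\|\phi\|_1}=\mathbf E^\phi_\pi[g].
\]
The first equality is the reversibility of $B$ with respect to Lebesgue measure. This proves (1). Part (2) follows from Lemma~\ref{lem:tube}, the identities $z/N=-X_0^+$ and $S_n/N=X_0^--X_0^+$, and the symmetry of $\pi$.

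\textbf{Step 4. The density.} Let $b$ be arbitrary, $T_+=T$ and $T_-=0$. By~\eqref{eq:cavity}, the density of $(S_0,\dots,S_\ell)$ is
\[
\frac{p(n',r)}{p(n,r)}\,\bQ_{n',r}\big(\mathcal N\le r-R_{n'}\big),
\]
where the arm is held fixed. It is uniformly bounded. Let $X_s=S_{s\ell/T}/N$ for $s\in[0,T]$, and let $\nu_+$ be the first marginal of $\nu$. By~\eqref{eq:slack}, \eqref{eq:arms} and the tightness of $X$, the density differs from
\[
e^{\lambda T}\int e^{-\mu A(X-X_T+y)}\,\nu_+(\dd y)
\]
by $o(1)$ in $\bP$-probability, and hence in $L^1(\bP)$.

If $b<b_c$, then $\nu_+=\pi$, and the substitution $y\mapsto X_T-y$ gives Theorem~\ref{thm:centre}(3). If $b\ge b_c$, then $\nu_+=\delta_\infty$, and the last display equals $e^{(\lambda-\kappa\mu)T}=1$. Together with Step~2, and with~\eqref{eq:slack} for $T_\pm=0$, this proves Theorem~\ref{thm:escape}.
\end{proof}

\appendix
\section{Uniqueness in the zero mass case}\label{sec:app}

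The theorem of Serrin and Tang quoted above does not cover $\omega=0$. We treat that case with the Pohozaev-type function of Erbe and Tang~\cite{ET} and the comparison method of~\cite{ET,ST}. The notation is local to this appendix.

\begin{lemma}\label{lem:zero}
Let $d\ge5$ and $f(s)=s(1-e^{-s^2})$. The equation $\Delta u+f(u)=0$ has at most one positive radial solution in $H^1(\R^d)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:zero}]
Let $F(s)=\int_0^sf$ and $\Phi=d+2-2dFf'/f^2$. With $y=s^2$,
\[
e^{2y}f^2\Phi=(2y+d)e^{2y}-\big(2dy^2+(4-d)y+2d\big)e^y+(2-d)y+d=\sum_{k\ge3}\frac{a_k}{k!}y^k,
\]
where $a_k=k(2^k-4)+d(2^k-2k^2+3k-2)$. We have $a_3=12-3d<0$, $a_4=48-6d$, $a_5=140-5d$, and $a_k>0$ for $k\ge6$. So the coefficients change sign exactly once. Hence there is $s_*>0$ with $\Phi<0$ on $(0,s_*)$ and $\Phi>0$ on $(s_*,\infty)$.

A solution $u(r)$ has $u'<0$ for $r>0$. The function
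\[
P=r^d\big(u'^2+2F(u)\big)+2d\,r^{d-1}u'\,\frac{F(u)}{f(u)}
\]
satisfies $\dd P/\dd r=r^{d-1}u'^2\Phi(u)$ and vanishes at $r=0$. Since $u\in H^1$ and $F(u)\le uf(u)$, it also tends to zero along a sequence $r\to\infty$. Regard $r$, $u'$, $P$ and $q=r^{d-1}|u'|$ as functions of the level $s=u(r)$, and set $q=0$ above $u(0)$. Then
\[
P(s)=\int_s^\infty q\,\Phi,\qquad P(0)=0,\qquad\frac{\dd}{\dd s}\log q=-\frac f{u'^2}\quad\text{on }(0,u(0)).
\]
The sign of $\Phi$ gives $u(0)>s_*$ and $P\ge0$.

Suppose that $u_1,u_2$ are solutions with $u_1(0)<u_2(0)$. Let $(s_0,u_1(0)]$ be the largest interval of levels, with this right endpoint, on which $|u_2'|>|u_1'|$. The ratio $q_2/q_1$ increases there. Let $c$ be its value at $\max(s_0,s_*)$. Then $(q_2-cq_1)\Phi$ is non-negative on $(s_0,\infty)$ and not identically zero, so
\[
P_2(s_0)>cP_1(s_0).
\]
This rules out $s_0=0$. Thus $u_1'=u_2'=:u'$ at level $s_0$, and $c\ge c_0:=(r_2/r_1)^{d-1}$ there. At that level,
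\[
0<P_2-c_0P_1=r_2^{d-1}(r_2-r_1)\big(u'^2+2F\big),
\]
so $r_2>r_1$. The differential equation then gives
\[
\frac{\dd}{\dd s}\big(u_2'^2-u_1'^2\big)\Big|_{s=s_0}=2(d-1)|u'|\Big(\frac1{r_2}-\frac1{r_1}\Big)<0.
\]
This contradicts $|u_2'|>|u_1'|$ just above $s_0$.
\end{proof}

\end{document}
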